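# The local Langlands correspondence for wild Carayol representations of GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let F be a non-archimedean local field of residue characteristic p, and let p divide n. We give an explicit formula for the Langlands parameter of a supercuspidal representation of $GL_n(F)$ whose Swan conductor s is prime to n. The formula holds for all such s when F has characteristic p, and for $s<n\,v_F(p)$ when F has characteristic zero. The parameter is the local Fourier transform of a representation induced from a character of a tame extension. Simple supercuspidals are the case $s=1$.

## 1. Introduction

Let k be the residue field of F, of cardinality q. Put $e_F=v_F(p)$, so $e_F=\infty$ in characteristic p. Write $\mathrm{rec}(\pi)$ for the Langlands parameter of π [LRS, HT, H3].

A supercuspidal representation of $GL_n(F)$ is *Carayol of type $(n,s)$* if its Swan conductor s is positive and prime to n. Its depth is $s/n$.

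### Previous results

- Adrian and Liu [AL] determined $\mathrm{rec}(\pi)$ for $s=1$ and $p\nmid n$. The whole essentially tame case, which includes $p\nmid n$, is due to Bushnell and Henniart [BH2]. See also the recent work [LS].
- For $s=1$ and $p\mid n$, the parameter was described up to twist in [BH3], and exactly by Imai and Tsushima [IT].
- The case $n=p$ was analysed by Kutzko, Henniart, Kutzko–Moy and Mœglin [K, H1, KM, M].
- Ueda [U] recently gave an explicit, purely local construction for $n=p=3$, in every depth. In characteristic 3 he views the parameter field as a tame extension of a second local field and applies a local Fourier transform. Our construction is of the same kind.
- For general $n=p^a$, Bushnell and Henniart [BH5] determined the ramification structure of Carayol parameters. Their effective correspondence [BH4] takes the totally wild parameters as given.

### Conventions

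Reciprocity sends uniformizers to geometric Frobenius elements. Fix a uniformizer t of F, and embed $k^\times$ in $F^\times$ by Teichmüller lifts. The additive character ψ of F has level one, and on tame extensions we use $\psi\circ\mathrm{tr}$. The symbol ε denotes the local constant at $1/2$. Fix $\mathbb C\simeq\overline{\mathbb Q}_\ell$ and a nontrivial character $\psi_0$ of k. If $F=k((t))$, we take $\psi(a)=\psi_0(\mathrm{Res}\,a\,dt/t)$.

A *datum* $(E,\beta,\theta)$ of type $(n,s)$ consists of a totally ramified, possibly inseparable, extension $E/F$ of degree n, an element β with $v_E(\beta)=-s$, and a character θ of $U_E^1$ such that
$$\theta(1+x)=\psi(\mathrm{tr}_{E/F}\,\beta x)\qquad(v_E(x)>s/2).$$
A datum defines a set $\Pi(\beta,\theta)$ of compactly induced representations, recalled in §2. Every Carayol representation lies in such a set.

### The construction

Assume $p\mid n$, and first let $F=k((t))$. Put
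$$z=-t/\beta,\qquad B=k((z))\subset E,\qquad \psi_B(a)=\psi_0(\mathrm{Res}\,a\,dz/z).$$
The extension $E/B$ is totally ramified of degree $n+s$, so it is **tame**. Let $\kappa=\det\mathrm{Ind}_{E/B}1$, and let $\lambda=\lambda_{E/B}(\psi_B)$ be the Langlands constant.

For an element a of a Laurent series field over k, let $[a]$ be the Artin–Schreier character $x\mapsto\psi_0(\mathrm{Res}\,a\,dx/x)$. Put $\mathfrak g=1$ if s is odd. If s is even, put
$$\mathfrak g=q^{-1/2}\sum_{x\in\mathfrak p_E^{s/2}/\mathfrak p_E^{s/2+1}}(\theta[\beta])(1+x)^{-1}\,\psi_0(\mathrm{Res}_E\,\beta x\,dz/z).$$

Put $y=1/z$. Laumon's local Fourier transform $\mathcal F^{\infty,0}$, with kernel $\psi_0(ty)$, takes representations of $W_B$ to representations of $W_F$. Let Φ be $\mathcal F^{\infty,0}$ twisted by the unramified character $\mathrm{Frob}\mapsto-q^{-1/2}$. For a character ξ of $E^\times$ extending θ, set
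$$\sigma_\xi=\Phi\big(\mathrm{Ind}_{E/B}\,\xi[\beta]\big).$$

If F has characteristic zero and $s<ne_F$, we make the same construction with Laurent series fields that agree with F and E modulo p. We then carry $\sigma_\xi$ back to $W_F$ by Deligne's isomorphism. Details, including the choice of ψ, are in §7.

**Theorem.** *Let $p\mid n$, $\gcd(n,s)=1$ and $0<s<ne_F$. Let $\pi\in\Pi(\beta,\theta)$ have central character $\omega_\pi$. There is a unique character ξ of $E^\times$ extending θ such that*
$$\xi|_{k^\times}=\kappa\,\omega_\pi|_{k^\times},\qquad \xi(t)=\kappa(-z)\,\lambda\,\mathfrak g\,\omega_\pi(t),\qquad \xi(\beta)=\lambda\,\mathfrak g\,\frac{\psi(\mathrm{tr}\,\beta)}{\varepsilon(\pi)}.$$
*For this character, $\mathrm{rec}(\pi)\simeq\sigma_\xi$.*

Here $\varepsilon(\pi)$ is the explicit finite sum (2.1). For odd s, the representation π is induced from a character Λ, and the last condition reads $\xi(\beta)=\lambda\Lambda(\beta)$.

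For example, take $E=F(t^{1/n})$, $\beta=t^{-s/n}$ and $\theta=1$. Up to an unramified twist, the parameter is then the wild part of the monodromy at $t=0$ of the sums $\sum_x\eta(x)\psi_0(x^s-tx^{n+s})$, for a multiplicative character η.

### What is new

The theorem allows every p, including 2, and every power of p dividing n. It leaves no twist undetermined. Together with [BH2], it covers all Carayol representations in characteristic p, and all those of depth less than one over every local field. To my knowledge, no general formula was known for $s>1$ and $p^2\mid n$.

We do not treat depth greater than $e_F$ in characteristic zero. Like [AL], and unlike [U], we use the existence of the correspondence.

As in [AL] and [BH3], we identify the parameter by twisted ε-factors. We show that the characters of one well-chosen tame extension suffice (§3). We then move the computation through the Fourier transform, where it involves only characters of tame extensions (§§4–6). The use of Laumon's transform in the local Langlands correspondence goes back to Henniart [H2].

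## 2. Carayol representations

In this section F and n are arbitrary. Given a datum, let $\mathfrak P^i\subset\mathrm{End}_F(E)$ consist of the maps that raise valuations by at least i. Put
$$H=U_E^1(1+\mathfrak P^{\lfloor s/2\rfloor+1}),\qquad J=E^\times(1+\mathfrak P^{\lceil s/2\rceil}).$$
Extend θ to H by $\theta(1+x)=\psi(\mathrm{tr}\,\beta x)$ for $x\in\mathfrak P^{\lfloor s/2\rfloor+1}$. Let $\Pi(\beta,\theta)$ be the set of irreducible representations of $\mathrm{Aut}_F(E)\simeq GL_n(F)$ that contain this character. We use three known facts.

**(A) Classification** [C, BK]. The members of $\Pi(\beta,\theta)$ are the representations $\text{c-Ind}_J\Lambda$, where Λ is irreducible and $\Lambda|_H$ is a multiple of θ. They are Carayol of type $(n,s)$, and every Carayol representation arises in this way. The tame characters φ of $E^\times$ act simply transitively on $\Pi(\beta,\theta)$ by $\Lambda\mapsto\Lambda\otimes\varphi$.

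**(B) Local constants** [BF, B]. With $Y=(1+\mathfrak P^{\lceil s/2\rceil})/(1+\mathfrak P^{\lfloor s/2\rfloor+1})$,
$$\varepsilon(\pi)=\frac{|Y|^{-1/2}}{\dim\Lambda}\sum_{g\in Y}\mathrm{tr}\,\Lambda\big((\beta g)^{-1}\big)\,\psi(\mathrm{tr}\,\beta g).\tag{2.1}$$
For $n=1$ this is the classical formula for a wild character.

The action of φ therefore multiplies $\omega_\pi$ by $\varphi|_{F^\times}$ and $\varepsilon(\pi)$ by $\varphi(\beta)^{-1}$. Since $F^\times$ and β generate $E^\times/U_E^1$, a member of $\Pi(\beta,\theta)$ is determined by $\omega_\pi$ and $\varepsilon(\pi)$.

**(C) Tame lifting** [BH1], [BH4, §6]. Let $K/F$ be totally tamely ramified of degree m prime to n, and let $\pi\in\Pi(\beta,\theta)$. Then $\mathrm{rec}(\pi)|_{W_K}=\mathrm{rec}(\pi_K)$, where $\pi_K$ belongs to the datum $(KE,\beta,\theta\circ N_{KE/E})$ over K, of type $(n,ms)$.

Indeed, the restriction has the single slope $ms/n$, so it is irreducible. By [BH4], the endo-class of $\pi_K$ is a $K/F$-lift of that of π. The lift is unique because $K\otimes_FE$ is a field. It is obtained by transferring θ to $\mathrm{Aut}_F(KE)$, where it equals $\theta\circ\det_E$ on the centralizer of E, and restricting to $\mathrm{Aut}_K(KE)$. This gives the stated datum.

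**Lemma 2.1.** *Let $\pi\in\Pi(\beta,\theta)$. Let $\alpha\in F$ have valuation $-r$, where $0<r<s/n$. Let χ be a character of $F^\times$ with $\chi(1+x)=\psi(\alpha x)$ for $v_F(x)>r/2$. Then*
$$\varepsilon(\pi\otimes\chi)=\varepsilon(\pi)\,\theta(1+\alpha/\beta)^{-1}\,\chi\big(N_{E/F}(\alpha+\beta)\big)^{-1}\,\psi(n\alpha).$$

*Proof.* The eigenvalues of $x\in\mathfrak P^{\lceil s/2\rceil}$ have F-valuation greater than $r/2$. Hence $\chi(\det(1+x))=\psi(\alpha\,\mathrm{tr}\,x)$. So (2.1) applies to $\pi\otimes\chi$, with $\alpha+\beta$ and $\Lambda\otimes\chi\circ\det$ in place of β and Λ. Its term at g is the corresponding term for π multiplied by
$$\theta(1+\alpha/\beta)^{-1}\,\chi(N_{E/F}(\alpha+\beta))^{-1}\,\psi(-\alpha\,\mathrm{tr}(g-1))\,\psi(\alpha\,\mathrm{tr}\,g).$$
The last two factors have product $\psi(n\alpha)$. ∎

## 3. A converse theorem

From now on $p\mid n$. Choose positive integers m and r with
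$$ms-rn=1,\qquad m>2n,\qquad p\nmid m(m+r).$$
This is possible: $p\nmid m$ is automatic, and replacing $(m,r)$ by $(m+n,r+s)$ changes $m+r$ by a number prime to p. Note that $r\ge2$.

Let $K=F(u)$ with $u^m=t$. Let $\mathcal X$ be the set of pairs $(\chi,\alpha)$, where $\alpha\in u^{-r}U_K^1$ and χ is a character of $K^\times$ that is trivial on u and $k^\times$ and satisfies
$$\chi(1+x)=\psi_K(\alpha x)\qquad(v_K(x)>r/2).$$
Every $\alpha\in u^{-r}U_K^1$ occurs. For two functions $\mathcal X\to\mathbb C^\times$, we write $\sim$ if their ratio is constant. Define
$$S_{\beta,\theta}(\chi,\alpha)=\theta\big(N_{KE/E}(1+\alpha/\beta)\big)\,\chi\big(N_{KE/K}(\alpha+\beta)\big).$$

**Proposition 3.1.** *Let π be Carayol of type $(n,s)$, with no restriction on F or on the depth. Then $\pi\in\Pi(\beta,\theta)$ if and only if*
$$\varepsilon\big(\mathrm{rec}(\pi)|_{W_K}\otimes\chi\big)\sim S_{\beta,\theta}(\chi,\alpha)^{-1}\,\psi_K(n\alpha).\tag{3.1}$$

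*Proof.* Necessity follows from (C) and from Lemma 2.1 over K. Conversely, assume (3.1), and choose a datum $(E',\beta',\theta')$ for π. Then $S_{\beta,\theta}\sim S_{\beta',\theta'}$.

*Step 1: we may take $\beta'=\beta$.* Put $f(X)=N_{E/F}(X+\beta)$ and $f_1(X)=N_{E'/F}(X+\beta')$. Fix α, and multiply χ by an arbitrary character of $U_K^1/U_K^{\lfloor r/2\rfloor+1}$. Both $f(\alpha)$ and $f_1(\alpha)$ have valuation $-ms$, so we obtain
$$f_1(\alpha)\in c\,f(\alpha)\,U_K^{\lfloor r/2\rfloor+1}\quad\text{for some }c\in k^\times.$$
Write $f_1-cf=\sum_{a=0}^nh_aX^a$. The nonzero terms $h_a\alpha^a$ have distinct valuations modulo m. Hence, for every a,
$$m\,v_F(h_a)-ar>-ms+r/2.$$
If $c\ne1$, the case $a=n$ gives $1>r/2$, which is false. So $c=1$ and $h_n=0$. For $a<n$, multiplying by $n/m$ gives
$$n\,v_F(h_a)+ns>(a+\tfrac12)(s-\tfrac1m)>(a+\tfrac12)s-\tfrac12.$$
The outer terms lie in $\frac12\mathbb Z$. Therefore $v_E(h_a\beta^a)\ge-ns+s/2$.

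The basis elements $1,\beta,\dots,\beta^{n-1}$ of E have distinct valuations modulo n. Realize $\beta'$ in $\mathrm{End}_F(E)$ by its companion matrix in this basis. Then $\beta'-\beta$ kills $\beta^a$ for $a<n-1$, and sends $\beta^{n-1}$ to $\pm\sum h_a(-\beta)^a$. Thus $\beta'-\beta\in\mathfrak P^{-\lfloor s/2\rfloor}$.

It follows that a monomial $t^a\beta^b$ of valuation i is congruent to $t^a\beta'^b$ modulo $\mathfrak P^{i+\lceil s/2\rceil}$. So β and $\beta'$ define the same filtration $\mathfrak P^i$ and the same group H. They also define the same character of $1+\mathfrak P^{\lfloor s/2\rfloor+1}$. After restricting the character $\theta'$ of H to $U_E^1$, we may therefore assume that π belongs to a datum $(E,\beta,\theta')$.

*Step 2: $\theta'=\theta$.* Apply necessity to this new datum. It shows that $\theta'/\theta$ is constant on the elements $N_{KE/E}(1+\alpha/\beta)$. It is enough to prove that every $x\in U_E^1$ has this form.

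Let $G_0(X)=X^m-(-1)^mt^{-r}$. Then $G_0(\beta)\beta^{-m}\in U_E^1$, so we can write
$$x-G_0(\beta)\beta^{-m}=\sum_{a=1}^nd_a\beta^{-a},\qquad d_a\in F,\quad n\,v_F(d_a)+as\ge1.$$
Put $G=G_0+\sum d_aX^{m-a}$. We have
$$n\,v_K(d_au^{ra})=m\,(n\,v_F(d_a)+as)-a>0.$$
Hence $(-u^r)^mG(-u^{-r}X)\equiv X^m-1\pmod{\mathfrak p_K}$. By Hensel's lemma, G has a root $-\alpha$ with $\alpha\in u^{-r}U_K^1$. Since α generates K, we have $G(X)=N_{K/F}(X+\alpha)$. Therefore $N_{KE/E}(1+\alpha/\beta)=G(\beta)\beta^{-m}=x$. ∎

## 4. The determinant and local constant of $\sigma_\xi$

In §§4–6, $F=k((t))$. Sheaves are lisse Weil $\overline{\mathbb Q}_\ell$-sheaves, and cohomology is taken over $\bar k$. We write $\mathcal L(a)$ for the Artin–Schreier sheaf with trace function $\psi_0(a)$. Its local characters are the characters $[a]$.

### Results used

Let G be a sheaf on $\mathbb G_m=\mathrm{Spec}\,k[x^{\pm1}]$. Let $G_0$ and $G_\infty$ be its local representations, over $k((x))$ and $k((1/x))$. On both fields we use the additive character given by $\psi_0$ of the constant term. Reciprocity gives
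$$\det G_0(c)=\det G_\infty(c)^{-1}\quad(c\in k^\times),\qquad \det G_0(x)=\det G_\infty(1/x).\tag{4.1}$$

Let $\varepsilon_0$ be Deligne's modified local constant for the self-dual measure [D1]. It is multiplicative in exact sequences, and $\varepsilon_0(1)=-q^{-1/2}$. If V is totally wild, meaning that all its slopes are positive, then $\varepsilon_0(V)=q^{\mathrm{sw}(V)/2}\varepsilon(V)$. For any V and any unramified W,
$$\varepsilon_0(V\otimes W)=\varepsilon_0(V)^{\dim W}\det W(\mathrm{Frob})^{\mathrm{sw}(V)}.\tag{4.2}$$

Put $D(G)=\det(-\mathrm{Frob},R\Gamma_c(\mathbb G_m,G))^{-1}$. Laumon's product formula [L, 3.2.1.1], applied to $dx/x$, reads
$$D(G)=\det G_\infty(-1)\,\varepsilon_0(G_0)\,\varepsilon_0(G_\infty).\tag{4.3}$$

We also use the following facts from [L, §§2.3–2.5].

**(F1)** Suppose the slopes of $G_\infty$ are less than 1, and one of $G_0$, $G_\infty$ is totally wild. The groups $H_c^1(\mathbb G_m,G\otimes\mathcal L(xx'))$ form a lisse sheaf $\hat G$ on $x'\ne0$, and the other $H_c^i$ vanish. We have $\hat G_\infty=\mathcal F^{0,\infty}G_0$. There is an exact sequence, with unramified first term,
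$$0\to H_c^1(\mathbb G_m,G)\to\hat G_0\to\mathcal F^{\infty,0}G_\infty\to0.$$

**(F2)** Let V have dimension d and single slope $a/d$. Then $\mathcal F^{0,\infty}V$ has dimension $d+a$ and single slope $a/(d+a)$. If $a<d$, then $\mathcal F^{\infty,0}V$ has dimension $d-a$ and single slope $a/(d-a)$.

**(F3)** Let V be tame and semisimple, and put $V'=\mathcal F^{0,\infty}V$. Then $\varepsilon_0(V')=\varepsilon_0(V)$, the two determinants agree on $k^\times$, and
$$\det V'(1/x')=(-q^{1/2})^{\dim V}\varepsilon_0(V)\det V(x).$$
For a character, (F3) comes from the identity $-\sum_x\eta(x)\psi_0(xx')=-\eta(1/x')\sum_x\eta(x)\psi_0(x)$. The general case follows by induction from finite extensions of k.

### The computation

Suppose γ has valuation $-a<0$ and $v(x)>a/2$. Then
$$[\gamma](1+x)=\psi_0(\mathrm{Res}\,\gamma\,dx)=\psi_0(-\mathrm{Res}\,x\,d\gamma).$$
Also $\psi(\mathrm{tr}_{E/F}\,x)=\psi_0(\mathrm{Res}_E\,x\,dt/t)$; both sides are 1 if $E/F$ is inseparable. Since $dz/z=dt/t-d\beta/\beta$, the character $\hat\xi=\xi[\beta]$ satisfies
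$$\hat\xi(1+x)=\psi_0(\mathrm{Res}_E\,\beta x\,dz/z)=\psi_B(\mathrm{tr}_{E/B}\,\beta x)\qquad(v_E(x)>s/2).\tag{4.4}$$

So $\rho=\mathrm{Ind}_{E/B}\hat\xi$ has dimension $n+s$ and single slope $s/(n+s)$. By (F2), $\sigma_\xi$ has dimension n and single slope $s/n$. Swan conductors are integers, so $\sigma_\xi$ is irreducible. Thus $\sigma_\xi=\mathrm{rec}(\pi_\xi)$ for a Carayol representation $\pi_\xi$ of type $(n,s)$.

Choose a uniformizer w of E with $z\in k^\times w^{n+s}$. By class field theory, $\hat\xi$ is the local character at $w=0$ of a rank one sheaf on $\mathbb G_m$ that is tame at $w=\infty$. Let R be its direct image on the torus with coordinate y. Then $R_\infty=\rho$, and $R_0$ is tame and semisimple. The space $V=H_c^1(\mathbb G_m,R)$ has dimension s.

**Proposition 4.1.** *We have*
$$\det\sigma_\xi|_{k^\times}=\kappa\,\xi|_{k^\times},\qquad \det\sigma_\xi(t)=\frac{\kappa(-z)\,\xi(t)}{\lambda\mathfrak g},\qquad \varepsilon(\sigma_\xi)=\frac{\lambda\mathfrak g\,\psi(\mathrm{tr}\,\beta)}{\xi(\beta)}.$$

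*Proof.* Put $\sigma'=\mathcal F^{\infty,0}\rho$. Extend R by zero to $\mathbb A^1$. Its Fourier transform has stalk V at $t=0$. By Fourier inversion, this transform has no compactly supported cohomology on $\mathbb A^1$. Hence $R\Gamma_c(\mathbb G_m,\hat R)=V[-1]$, and $D(\hat R)=D(R)$. Expanding both sides by (4.3), and using (F1) and (F3), we obtain
$$(-q^{-1/2})^s\,\varepsilon(\sigma')=\varepsilon(\rho).$$

By (4.1), (F1) and (F3), we have $\det\sigma'=\det\rho$ on $k^\times$, and
$$\det\sigma'(t)\,\det(\mathrm{Frob},V)=(-q^{1/2})^{n+s}\varepsilon_0(R_0)\det\rho(z).$$
Formula (4.3) for R gives
$$\det(\mathrm{Frob},V)=(-q^{1/2})^s\det\rho(-1)\,\varepsilon_0(R_0)\,\varepsilon(\rho).$$
After the twist in the definition of Φ, these identities become
$$\varepsilon(\sigma_\xi)=\varepsilon(\rho),\qquad \det\sigma_\xi|_{k^\times}=\det\rho|_{k^\times},\qquad \det\sigma_\xi(t)=\det\rho(-z)/\varepsilon(\rho).$$

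Now $\det\rho=\kappa\,\hat\xi|_{B^\times}$. The character $[\beta]$ is trivial on $k^\times$ and on β, and
$$[\beta](-z)=\psi_B(\mathrm{tr}_{E/B}\,\beta)=\psi(\mathrm{tr}_{E/F}\,\beta).$$
By (4.4) and (2.1) for a character, $\varepsilon(\rho)=\lambda\mathfrak g\,\xi(\beta)^{-1}\psi(\mathrm{tr}\,\beta)$. The result follows because $-z\beta=t$. ∎

## 5. The Fourier transform of a test character

Fix $(\chi,\alpha)\in\mathcal X$. Write $\alpha=\sum_{i\le r}a_iu^{-i}$, so that $a_r=1$.

Let $\mathbf U$ be the algebraic group of series $1+b_1Z+\dots+b_rZ^r$ modulo $Z^{r+1}$. Regard χ as a character of $\mathbf U(k)$ by putting $Z=u$. The Lang isogeny gives a multiplicative rank one sheaf $\mathcal M$ on $\mathbf U$ with trace function χ. Since $dt/t=m\,du/u$, the restriction of $\mathcal M$ to the subgroup $1+\sum_{i>r/2}b_iZ^i$ is $\mathcal L(m\sum a_ib_i)$.

Let $\mathcal N$ be the pullback of $\mathcal M^{-1}$ by $x\mapsto1-Z/x$. By geometric class field theory, $\mathcal N_0=\chi$ and $\mathcal N_\infty$ is trivial. Let T be the direct image of $\mathcal N|_{\mathbb G_m}$ under $t=x^m$. Then $T_0=\tau:=\mathrm{Ind}_{K/F}\chi$, while $T_\infty$ is tame and independent of χ.

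Put $\hat\tau=\hat T_\infty$, a representation of $W_B$. By (F2), it has dimension $m+r$ and single slope $r/(m+r)$, so it is irreducible.

Embed B in K by $z\mapsto t/\alpha$. Since $t/\alpha\in u^{m+r}U_K^1$, the extension $K/B$ is isomorphic to $B(z^{1/(m+r)})$ for every α.

**Lemma 5.1.** *There is a tame character δ of $K^\times$ such that $\hat\tau\simeq\mathrm{Ind}_{K/B}(\chi[\alpha]\delta)$.*

For odd p this is a weak form of the stationary phase formula of Fu and Abbes–Saito [Fu, AS]. We follow the blow-up method of [AS], in a form that includes $p=2$.

*Proof.* Put $h=u^{r/2}$. The extension $K(h)/K$ is tame, because r is even when $p=2$. Let O be the ring of integers of $K(h)$.

The representation $\hat\tau|_{W_K}\otimes(\chi[\alpha])^{-1}$ is $H_c^1(\mathbb G_{m,\bar K},\mathcal G)$, where
$$\mathcal G=\mathcal N(x)\otimes\mathcal N(u)^{-1}\otimes\mathcal L\big(\alpha((x/u)^m-1)\big).$$
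Introduce a coordinate v by $u/x=1+hv$, and put $X=\mathrm{Spec}\,O[v,(1+hv)^{-1}]$. This scheme is smooth over O, with generic fibre $\mathbb G_m$ and special fibre $\mathbb A^1$.

*The sheaf $\mathcal G$ extends to X.* In $\mathbf U$ we have $(1-Z/x)/(1-Z/u)=1-A-A'$, where
$$A=hv\sum_{1\le i\le r/2}(Z/u)^i,\qquad A'=hv\sum_{r/2<i\le r}(Z/u)^i.$$
Since $A'^2=0$, this equals $g\,(1+A')^{-1}$ with $g=1-A-AA'$. The coefficients of g lie in $O[v]$. By multiplicativity, $\mathcal G=g^*\mathcal M^{-1}\otimes\mathcal L(\phi)$, where
$$\phi=-mhv\sum_{i\le r/2}a_iu^{-i}+\alpha\big((1+hv)^{-m}-1+mhv\big).$$
The function ϕ is regular on X. So $\mathcal G$ extends to a lisse sheaf on X. Let $\bar{\mathcal G}$ be its special fibre.

*The special fibre.* The reduction of ϕ is $\binom{m+1}2v^2$ plus a linear term. The reduction of g is
$$\bar g(v)=\begin{cases}1-vZ^{r/2}-(\tfrac r2-1)v^2Z^r&\text{if }r\text{ is even},\\[2pt] 1-\tfrac{r-1}2v^2Z^r&\text{if }r\text{ is odd}.\end{cases}$$
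In both cases $\bar g(v)\bar g(v')=\bar g(v+v')\,(1+(r-1)vv'Z^r)$. So the trace function Q of $\bar{\mathcal G}$ satisfies
$$Q(v+v')=Q(v)\,Q(v')\,\psi_0\big(m(m+r)vv'\big).$$
As $p\nmid m(m+r)$, it follows that $|\sum_{v\in k}Q(v)|=q^{1/2}$. Hence $\bar{\mathcal G}$ is not geometrically constant, so it is wild at infinity. The map $H_c^1(\mathbb A^1,\bar{\mathcal G})\to H^1(\mathbb A^1,\bar{\mathcal G})$ is therefore an isomorphism. These spaces are nonzero by the trace formula.

*Conclusion.* Extend $\mathcal G$ by zero to $\mathbb P^1_O$, and let Ψ be its complex of nearby cycles. By smoothness, $\Psi|_{\mathbb A^1}=\bar{\mathcal G}$, with trivial action of inertia. The isomorphism above factors equivariantly through $H^1(\mathbb P^1,\Psi)$. By proper base change, this group is $H_c^1(\mathbb G_{m,\bar K},\mathcal G)$. It therefore has a nonzero vector fixed by the wild inertia group $\mathcal P$.

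Thus $\hat\tau|_{\mathcal P}$ contains $\chi[\alpha]|_{\mathcal P}$. The stabilizer of this character in $W_B$ is $W_{B'}$, for some field $B\subset B'\subset K$. The character extends to $W_{B'}$ [BH4, 1.3], so its slope $[B':B]\,r/(m+r)$ over $B'$ is an integer. This forces $B'=K$. The lemma now follows from Clifford theory, since $\dim\hat\tau=[K:B]$. ∎

## 6. The twisted local constants of $\sigma_\xi$

We first compare norms over F with norms over B.

**Lemma 6.1.** *Let $M/F$ be totally ramified of degree d. Let $\gamma\in M$ have valuation $-a<0$, with a prime to d, and embed B in M by $z\mapsto-t/\gamma$. Put*
$$f_F(X)=N_{M/F}(1-X\gamma),\qquad f_B(X)=N_{M/B}(1-X\gamma).$$
*After the substitution $z=-tX$, we have $f_B\in f_F\cdot(1+tX\,k[[t,X]])$.*

*Proof.* The degree of $M/B$ is $a+d$. Write $z^af_B=z^a+\sum_{i=1}^{a+d}c_i(z)X^i$. Then $v_B(c_i)\ge a-ia/(a+d)$, and $c_{a+d}$ is a unit.

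Substitute $z=-tX$ and divide by $(-X)^a$. This shows that $t^af_B$ lies in $k[[t,X]]$. It is congruent to $t^a$ modulo X, and to a nonzero constant times $X^d$ modulo t. The polynomial $t^af_F$ has the same properties.

Both vanish at $X=1/\gamma$, which has degree d over F. So Weierstrass division of $t^af_B$ by $t^af_F$ has zero remainder. The quotient is 1 modulo X and constant modulo t. Hence it is 1 modulo $tX$. ∎

**Proposition 6.2.** *On $\mathcal X$ we have $\varepsilon(\sigma_\xi|_{W_K}\otimes\chi)\sim S_{\beta,\theta}(\chi,\alpha)^{-1}$.*

*Proof.* By inductivity of local constants, the left side is $\sim\varepsilon(\sigma_\xi\otimes\tau)$.

*Step 1: passage from F to B.* Compute the compactly supported cohomology of $(T\boxtimes R)\otimes\mathcal L(ty)$ on $\mathbb G_m^2$ by each of the two projections. This gives
$$D(T\otimes\hat R)=D(\hat T\otimes R).$$
Apply (4.3) to both sides.

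On the left, the local representation at ∞ does not depend on χ. By (F1) and (4.2), the contribution at 0 is $\sim\varepsilon(\sigma_\xi\otimes\tau)\,\varepsilon(\tau)^s$.

On the right, $\hat T_0$ is an extension of the fixed representation $\mathcal F^{\infty,0}T_\infty$ by an unramified representation of dimension r. Since $R_0$ is tame, (4.2) shows that the contribution at 0 is constant. The sign in (4.3) is constant by (4.1). Hence
$$\varepsilon(\sigma_\xi\otimes\tau)\,\varepsilon(\tau)^s\sim\varepsilon(\rho\otimes\hat\tau).\tag{6.1}$$

The character $\det\hat\tau$ is tame, since $\hat\tau$ has slope less than 1. By (4.1) and the description of $\hat T_0$, its restriction to $k^\times$ is independent of χ, and
$$\det\hat\tau(z)=\det\hat T_0(y)\sim D(T)\sim\varepsilon(\tau).\tag{6.2}$$

*Step 2: the computation over B.* We have $(m+r)s-r(n+s)=1$. So $L=E\otimes_BK$ is a field, totally tamely ramified over B, and $v_L(\alpha/\beta)=1$. Put
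$$P=N_{L/E}(1+\alpha/\beta),\qquad P'=N_{L/K}(1+\alpha/\beta),\qquad \hat\chi=\chi[\alpha]\delta.$$
By Lemma 5.1, $\rho\otimes\hat\tau$ is induced from the character $(\hat\xi\circ N_{L/E})(\hat\chi\circ N_{L/K})$ of $L^\times$.

The proof of (4.4) also gives $\hat\chi(1+x)=\psi_B(\mathrm{tr}_{K/B}\,\alpha x)$ for $v_K(x)>r/2$. So Lemma 2.1 applies to these two characters of $L^\times$, with the elements β and α. It gives
$$\varepsilon(\rho\otimes\hat\tau)=\varepsilon(\rho\otimes\mathrm{Ind}_{K/B}1)\;\hat\xi(P)^{-1}\,\hat\chi\big(P'\,N_{E/B}\beta\big)^{-1}\,\psi_B(\mathrm{tr}_{L/B}\,\alpha).$$
The first factor is constant, because the isomorphism class of $K/B$ is fixed. We have $N_{E/B}\beta\in z^{-s}k^\times U_B^1$ and $\hat\chi|_{B^\times}=\det\hat\tau\cdot\det\mathrm{Ind}_{K/B}1$. So (6.2) gives $\hat\chi(N_{E/B}\beta)^{-1}\sim\varepsilon(\tau)^s$.

The Artin–Schreier factors cancel. Indeed, exact forms have no residue, so
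$$\begin{aligned}
\mathrm{Res}_E\,\beta\,d\log P+\mathrm{Res}_K\,\alpha\,d\log P'
&=\mathrm{Res}_L\,(\alpha+\beta)\,d\log(1+\alpha/\beta)\\
&=-\mathrm{Res}_L\,\alpha\,d\log\beta\\
&=-\mathrm{Res}_K\,\alpha\,d\log N_{E/B}\beta\\
&=s\,\mathrm{Res}_K\,\alpha\,dz/z.
\end{aligned}$$
The last equality uses $v_K(\alpha z)>0$. Since $[L:K]=n+s\equiv s\pmod p$, we get $[\beta](P)\,[\alpha](P')=\psi_B(\mathrm{tr}_{L/B}\,\alpha)$. Also $\delta(P')=1$. Combining these facts with (6.1) gives
$$\varepsilon(\sigma_\xi\otimes\tau)\sim\theta(P)^{-1}\chi(P')^{-1}.\tag{6.3}$$

*Step 3: return to F.* Apply Lemma 6.1 with $M=K$ and $\gamma=-\alpha$, and evaluate at $X=1/\beta\in E$. This gives
$$P\in N_{KE/E}(1+\alpha/\beta)\,U_E^{n+s}.$$
Apply it again with $M=E$ and $\gamma=\beta$, and evaluate at $X=-1/\alpha\in K$. This gives
$$N_{L/K}(\alpha+\beta)\in\alpha^s\,N_{KE/K}(\alpha+\beta)\,U_K^{m+r}.$$
Divide by $N_{E/B}\beta$ and use $\alpha z=t$ in K. We obtain
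$$P'\in t^s\,k^\times\,N_{KE/K}(\alpha+\beta)\,U_K^{m+r}.$$
Now θ is trivial on $U_E^{s+1}$, and χ is trivial on t, $k^\times$ and $U_K^{r+1}$. So $\theta(P)\chi(P')=S_{\beta,\theta}(\chi,\alpha)$, and (6.3) finishes the proof. ∎

## 7. Proof of the theorem

### Characteristic p

Here $\psi_K(n\alpha)=1$. By Propositions 6.2 and 3.1, $\pi_\xi\in\Pi(\beta,\theta)$ for every extension ξ of θ.

Let φ be a tame character of $E^\times$. By Proposition 4.1, replacing ξ by $\xi\varphi$ multiplies the central character of $\pi_\xi$ by $\varphi|_{F^\times}$, and its local constant by $\varphi(\beta)^{-1}$. By (A) and (B), the map $\xi\mapsto\pi_\xi$ is therefore a bijection from the extensions of θ onto $\Pi(\beta,\theta)$.

Again by (B) and Proposition 4.1, we have $\pi_\xi=\pi$ exactly when the three equations of the theorem hold. ∎

### Characteristic zero

Let M be a p-adic field with residue field k and uniformizer w, and put $M^\flat=k((w))$. Teichmüller expansions give identifications
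$$\mathfrak p_M^i/\mathfrak p_M^{i+e_M}=\mathfrak p_{M^\flat}^i/\mathfrak p_{M^\flat}^{i+e_M}\qquad(i\in\mathbb Z).$$
They are compatible with sums, products and inclusions. They also identify $M^\times/U_M^{e_M}$ with its counterpart.

Apply this to $(F,t)$, to $(K,u)$, and to E with any uniformizer. Choose elements of $E^\flat$ corresponding to t and β. The first makes $E^\flat$ an extension of $F^\flat$ of degree n; call the second $\beta^\flat$. Choose ψ to agree with the additive character of $F^\flat$ on $\mathfrak p_F^{1-e_F}/\mathfrak p_F$.

Deligne [D2, §§3.5–3.7] identifies the representations of $W_F$ and of $W_{F^\flat}$ whose slopes are less than $e_F$. The identification preserves slopes, tensor products and local constants. It is compatible with class field theory and with passage to tame extensions.

In the bases given by powers of the uniformizers, corresponding elements of $\mathfrak p_E^i$ and $\mathfrak p_{E^\flat}^i$ have corresponding multiplication matrices. So the j-th elementary symmetric functions of their eigenvalues correspond in
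$$\mathfrak p_F^{\lceil ij/n\rceil}\big/\mathfrak p_F^{\lceil ij/n\rceil+e_F}.$$
The same holds for K, with m in place of n.

Since $s<ne_F$, the characters θ and ξ can be viewed over $E^\flat$. The case $j=1$ shows that $(E^\flat,\beta^\flat,\theta)$ is a datum and that $\psi(\mathrm{tr}\,\beta)$ is unchanged. Define z, B, κ, λ, $\mathfrak g$ and $\sigma_\xi$ from this datum. The slope of $\sigma_\xi$ is $s/n<e_F$, so we may transport $\sigma_\xi$ to $W_F$. Proposition 4.1 then holds over F.

Since $r<me_F$, each $(\chi,\alpha)\in\mathcal X$ has a counterpart $(\chi,\alpha^\flat)$. Let $c_j(\alpha)$ and $c_j(\beta)$ denote the elementary symmetric functions over F. Then
$$N_{KE/E}(1+\alpha/\beta)=\sum_jc_j(\alpha)\beta^{-j},\qquad t^sN_{KE/K}(\alpha+\beta)=\sum_jt^sc_j(\beta)\alpha^{n-j}.$$
The bounds $v_F(c_j(\alpha))\ge-jr/m$ and $v_F(c_j(\beta))\ge-js/n$ make every term integral. So these two units agree with their counterparts modulo p. Hence $S_{\beta,\theta}(\chi,\alpha)=S_{\beta^\flat,\theta}(\chi,\alpha^\flat)$, and Proposition 6.2 holds over F.

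Finally, $v_K(n\alpha)\ge me_F-r>0$, so $\psi_K(n\alpha)=1$. Proposition 3.1 was proved for every F. The argument given in characteristic p now applies unchanged. ∎

## 8. Consequences beyond the Carayol case

**Corollary.**

1. *If F has characteristic p, the theorem and [BH2] give the parameter of every supercuspidal representation of $GL_p(F)$.*
2. *Let π be any supercuspidal representation of $GL_n(F)$. Assume either that $p\nmid\mathrm{sw}(\pi)$ and $\mathrm{sw}(\pi)<ne_F$, or that F has characteristic p and $p^2\nmid n$. Then the theorem and class field theory give the restriction of $\mathrm{rec}(\pi)$ to wild inertia.*

*Proof.* A supercuspidal representation of $GL_p(F)$ is either essentially tame or a character twist of a Carayol representation [C]. This proves (1).

For (2), let $F'/F$ be a tame parameter field of π. The endo-class of π has a totally wild $F'/F$-lift, of degree $p^a$ dividing n. Let $\pi'$ be a supercuspidal representation of $GL_{p^a}(F')$ with this endo-class. By [BH4, §6], $\mathrm{rec}(\pi)|_{\mathcal P}$ is a multiple of the sum of the distinct $W_F$-conjugates of $\mathrm{rec}(\pi')|_{\mathcal P}$.

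If $a=0$, then $\pi'$ is a character. Suppose $a>0$. Under the first hypothesis, $\pi'$ has depth $e(F'/F)\,\mathrm{sw}(\pi)/n$. This is less than $e_{F'}$, and its denominator is divisible by $p^a$. So $\pi'$ is Carayol and the theorem applies. Under the second hypothesis $a=1$, and (1) applies. ∎

## References

- [AS] A. Abbes, T. Saito, *Local Fourier transform and epsilon factors*, Compositio Math. 146 (2010).
- [AL] M. Adrian, B. Liu, *The local Langlands correspondence for simple supercuspidal representations of GL_n(F)*, arXiv:1310.2585.
- [B] C. Bushnell, *Hereditary orders, Gauss sums and supercuspidal representations of GL_N*, J. reine angew. Math. 375/376 (1987).
- [BF] C. Bushnell, A. Fröhlich, *Non-abelian congruence Gauss sums and p-adic simple algebras*, Proc. London Math. Soc. 50 (1985).
- [BH1] C. Bushnell, G. Henniart, *Local tame lifting for GL(N). I*, Publ. Math. IHÉS 83 (1996).
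- [BH2] C. Bushnell, G. Henniart, *The essentially tame local Langlands correspondence I–III*, J. Amer. Math. Soc. 18 (2005); Compositio Math. 141 (2005); Proc. London Math. Soc. 101 (2010).
- [BH3] C. Bushnell, G. Henniart, *Langlands parameters for epipelagic representations of GL_n*, Math. Ann. 358 (2014).
- [BH4] C. Bushnell, G. Henniart, *To an effective local Langlands correspondence*, Mem. Amer. Math. Soc. 231 (2014).
- [BH5] C. Bushnell, G. Henniart, *Local Langlands correspondence and ramification for Carayol representations*, Compositio Math. 155 (2019).
- [BK] C. Bushnell, P. Kutzko, *The admissible dual of GL(N) via compact open subgroups*, Ann. of Math. Studies 129 (1993).
- [C] H. Carayol, *Représentations cuspidales du groupe linéaire*, Ann. Sci. ÉNS 17 (1984).
- [D1] P. Deligne, *Les constantes des équations fonctionnelles des fonctions L*, Lecture Notes in Math. 349 (1973).
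- [D2] P. Deligne, *Les corps locaux de caractéristique p, limites de corps locaux de caractéristique 0*, in Représentations des groupes réductifs sur un corps local, Hermann (1984).
- [Fu] L. Fu, *Calculation of ℓ-adic local Fourier transformations*, Manuscripta Math. 133 (2010).
- [HT] M. Harris, R. Taylor, *The geometry and cohomology of some simple Shimura varieties*, Ann. of Math. Studies 151 (2001).
- [H1] G. Henniart, *La conjecture de Langlands locale pour GL(3)*, Mém. Soc. Math. France 11–12 (1984).
- [H2] G. Henniart, *La conjecture de Langlands locale numérique pour GL(n)*, Ann. Sci. ÉNS 21 (1988).
- [H3] G. Henniart, *Une preuve simple des conjectures de Langlands pour GL(n) sur un corps p-adique*, Invent. Math. 139 (2000).
- [IT] N. Imai, T. Tsushima, *Local Galois representations of Swan conductor one*, arXiv:1509.02960.
- [K] P. Kutzko, *The Langlands conjecture for GL_2 of a local field*, Ann. of Math. 112 (1980).
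- [KM] P. Kutzko, A. Moy, *On the local Langlands conjecture in prime dimension*, Ann. of Math. 121 (1985).
- [L] G. Laumon, *Transformation de Fourier, constantes d'équations fonctionnelles et conjecture de Weil*, Publ. Math. IHÉS 65 (1987).
- [LRS] G. Laumon, M. Rapoport, U. Stuhler, *D-elliptic sheaves and the Langlands correspondence*, Invent. Math. 113 (1993).
- [LS] D. Luo, S. Stevens, *The local Langlands correspondence for middle supercuspidal representations of p-adic GL(2n)*, arXiv:2608.20225.
- [M] C. Mœglin, *Sur la correspondance de Langlands–Kazhdan*, J. Math. Pures Appl. 69 (1990).
- [U] F. Ueda, *Local constructions for the local Langlands correspondence for GL_3*, arXiv:2612.08157.
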